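# Branch-width in single-exponential time, with an optimal time–approximation trade-off

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find a branch-decomposition of width at most $k$ of any connectivity function on $n$ elements, if one exists, in deterministic time $2^{O(k)}n^{O(1)}$. This covers branch-width of graphs, hypergraphs and matroids, rank-width, and carving-width. The best previous dependence on $k$ was $2^{O(k^2)}$, even for graphs. More generally, we achieve approximation ratio $\alpha$ in time $2^{O(k/\alpha)}n^{O(1)}$, which gives width quadratic in the optimum in polynomial time. We also prove that $2^{\Omega(k/\alpha)}$ oracle queries are necessary, even for matroids and randomized algorithms.

## 1. Introduction

Let $V$ be a set of $n\ge2$ elements and write $\overline X=V\setminus X$. A *connectivity function* is a submodular function $f:2^V\to\mathbb Z$ with $f(\emptyset)=0$ and $f(X)=f(\overline X)$. We call $f(X)$ the *order* of $X$.

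A *branch-decomposition* is a tree with leaf set $V$ whose internal nodes have degree three. Each edge partitions $V$ into two *sides*. The *width* is the largest order of a side, and the *branch-width* $\operatorname{bw}(f)$ is the minimum width. Branch-width of graphs, hypergraphs, matroids and subspace arrangements, rank-width, and carving-width are all special cases [JKO].

We access $f$ through an oracle. Oracle calls and arithmetic operations take unit time.

### Previous results

Jeong, Kim and Oum [JKO], following Hliněný and Oum [HO], compute optimal decompositions in cubic time for fixed $k$ when $f$ is represented over a fixed finite field. The dependence on $n$ was later improved for rank-width [FK, KS] and for represented matroids [CKO]. For branch-width and carving-width of graphs there are linear-time algorithms [BT, TSB], whose dependence on $k$ is $2^{\Omega(k^3)}$.

For general connectivity functions, Oum and Seymour gave a constant-factor approximation in time $2^{O(k)}n^{O(1)}$ [OS1] and an exact algorithm in time $n^{O(k)}$ [OS2]. In 2026, Korhonen and Oum [KO] proved that the exact problem is fixed-parameter tractable, with running time
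$$2^{O(k)}n^6\log n+2^{O(k^2)}n.$$
This was also the best dependence on $k$ for rank-width, carving-width and graph branch-width.

In polynomial time, graph branch-width can be approximated well through tree-width [FHL]. For rank-width and matroid branch-width, I know of no earlier polynomial-time algorithm guaranteeing width polynomial in the optimum.

### New results

**Theorem 1.** There is a deterministic algorithm that, given $f$ and an integer $k\ge0$, runs in time $2^{O(k)}n^{O(1)}$ and either returns a branch-decomposition of width at most $k$ or correctly reports $\operatorname{bw}(f)>k$.

**Theorem 2.** There is a deterministic algorithm that, given $f$ and integers $k\ge0$ and $\alpha\ge1$, runs in time $2^{O(k/\alpha)}n^{O(1)}$ and either returns a branch-decomposition of width at most $\alpha k$ or correctly reports $\operatorname{bw}(f)>k$. In polynomial time one can find a branch-decomposition of width
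$$O\bigl(\operatorname{bw}(f)+\operatorname{bw}(f)^2/\log n\bigr).$$

**Theorem 3.** Let $k,\alpha\ge1$ be integers. Suppose a randomized algorithm is given the rank oracle of a matroid on $n=4\alpha k$ elements, and distinguishes branch-width at most $k$ from branch-width greater than $\alpha k$ with success probability at least $2/3$. Then it makes at least $\frac16e^{k/(4\alpha)}$ queries in the worst case.

So the exponent in Theorem 1 is optimal up to a constant factor. The same holds for Theorem 2 whenever $k/\alpha=\omega(\log k)$. With polynomially many queries one needs $\alpha=\Omega(k/\log n)$ on these instances, which matches the last statement of Theorem 2. These lower bounds concern the oracle model and do not assert hardness for explicitly given graphs.

Combining Theorem 1 with a reduction from [KO] gives near-linear time on graphs.

**Corollary 4.** For branch-width of graphs and hypergraphs, and for carving-width, the task in Theorem 1 can be solved in time $2^{O(k)}N\log N$, where $N$ is the input size.

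### Method

Branch-width is the maximum order of a tangle. We list all tangles, one order at a time. Grohe and Schweitzer [GS] did this in time $n^{O(k)}$. Three facts make a single-exponential bound possible.

1. A tangle of order $\ell$ is described by a verifiable list of at most $4^\ell$ sets (Section 3).
2. An approximate decomposition yields one small family of sets that contains witnesses for all extensions of a tangle (Lemma 4.2).
3. For any separation, we can either orient it correctly for all extensions at once, or produce a short list containing all extensions (Lemmas 4.4 and 4.5).

I have not tried to optimize constants.

## 2. Preliminaries

We write $X+v$ for $X\cup\{v\}$ and $X-v$ for $X\setminus\{v\}$. Connectivity functions are nonnegative and *posimodular*:
$$f(X)+f(Y)\ge f(X\setminus Y)+f(Y\setminus X).$$
For $S\subseteq U$, let $[S,U]=\{C:S\subseteq C\subseteq U\}$, and let $f[S,U]$ be the minimum of $f$ on $[S,U]$. The minimizers are closed under union and intersection, so there is a least and a greatest minimizer. Both can be found in polynomial time by submodular minimization [IFF, Sch].

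The following lemma is a variant of [KO, Proposition 3.1].

**Lemma 2.1 (covering).** Let $c\le3$. Given $R,U_1,\dots,U_c\subseteq V$ and $\ell\ge0$, in time $2^{O(\ell)}n^{O(1)}$ we can find sets $Y_j\subseteq U_j$ of order at most $\ell$ whose union contains $R$, or determine that none exist.

*Proof.* Search over tuples $(S_1,\dots,S_c)$, starting with empty sets. Let $C_j$ be the greatest minimizer on $[S_j,U_j]$. Abandon the branch if some $f(C_j)>\ell$. Otherwise return the $C_j$ if they cover $R$. If they do not, choose an uncovered $v\in R$, and for each $j$ with $v\in U_j$ recurse with $S_j$ replaced by $S_j+v$.

Since $C_j$ is the greatest minimizer, $f[S_j+v,U_j]>f[S_j,U_j]$. So the depth is at most $c\ell+1$. If a solution $(Y_j)$ exists, some branch maintains $S_j\subseteq Y_j$ for all $j$, and that branch ends in success. ∎

A *tangle of order* $\ell\ge0$ is a family $\mathcal T$ of sets of order less than $\ell$ such that:

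- **(T1)** if $f(X)<\ell$, then $X\in\mathcal T$ or $\overline X\in\mathcal T$;
- **(T2)** no three members of $\mathcal T$, not necessarily distinct, cover $V$;
- **(T3)** $V-v\notin\mathcal T$ for every $v\in V$.

Members of $\mathcal T$ are *small* and their complements are *big*. By (T1) and (T2), each set of order less than $\ell$ is either small or big, and not both. Such a set is small if it lies in the union of two small sets. The only tangle of order $0$ is empty.

We use two published facts about tangles of connectivity functions.

**Duality** ([RS]; see also [GGRW, GS]). The maximum order of a tangle equals $\operatorname{bw}(f)$.

**Counting.** For each $\ell$ there are $O(n)$ tangles of order $\ell$, with an absolute implied constant. This is a standard consequence of the tree-of-tangles theorem [GGW, Theorem 9.1]; see [GS].

The *rank function* of a tangle $\mathcal T$ of order $\ell$ (compare [GGRW]) is
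$$r_{\mathcal T}(X)=\min\bigl(\{\ell\}\cup\{f(Y):X\subseteq Y\in\mathcal T\}\bigr).$$
It is monotone. We call $X$ *spanning* if $r_{\mathcal T}(X)=\ell$, that is, if no small set contains $X$. Big sets are spanning. By (T1),
$$\text{if $C$ and $\overline C$ are both spanning, then } f(C)\ge\ell. \tag{1}$$

**Lemma 2.2.** If $X$ is not spanning, then
$$\operatorname{cl}_{\mathcal T}(X)=\{v:r_{\mathcal T}(X+v)=r_{\mathcal T}(X)\}$$
is small.

*Proof.* Put $p=r_{\mathcal T}(X)<\ell$, and let $\mathcal Y$ consist of the small supersets of $X$ of order $p$. For $Y,Y'\in\mathcal Y$ we have $f(Y\cap Y')\ge p$, since otherwise $Y\cap Y'$ would be a small superset of $X$ of lower order. Submodularity gives $f(Y\cup Y')\le p$. Hence $Y\cup Y'$ is small and belongs to $\mathcal Y$. So the union of all members of $\mathcal Y$ is small, and this union is $\operatorname{cl}_{\mathcal T}(X)$. ∎

## 3. Certificates for tangles

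For a family $\mathcal W$ of subsets of $V$, put
$$\mathcal T_\ell(\mathcal W)=\{X: f(X)<\ell\text{ and }X\cap W=\emptyset\text{ for some }W\in\mathcal W\}.$$
A *certificate* for a tangle $\mathcal T$ of order $\ell$ is a family $\mathcal W$ with $|\mathcal W|\le4^\ell$ and $\mathcal T=\mathcal T_\ell(\mathcal W)$. Certificates support two operations in time $2^{O(\ell)}n^{O(1)}$.

- **Rank.** The value $r_{\mathcal T}(X)$ is the minimum of $\ell$ and the numbers $f[X,\overline W]$, over all $W\in\mathcal W$ disjoint from $X$.
- **Equality.** Two tangles of order $\ell$ differ exactly when some set is small in the first and big in the second. For certificates $\mathcal W,\mathcal W'$, this means that $f[W',\overline W]<\ell$ for some disjoint $W\in\mathcal W$ and $W'\in\mathcal W'$.

**Lemma 3.1.** There is an algorithm that takes $\ell\ge1$ and an oracle for an arbitrary function $\rho:2^V\to\{0,\dots,\ell\}$. It runs in time $2^{O(\ell)}n^{O(1)}$, and either fails or returns a certificate for some tangle of order $\ell$. If $\rho=r_{\mathcal T}$ for a tangle $\mathcal T$ of order $\ell$, it returns a certificate for $\mathcal T$.

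*Proof.* Build a binary search tree on pairs $(I,O)$, starting from $(\emptyset,\emptyset)$. If one of $I,O$ has $\rho$-value $\ell$, add one such set to $\mathcal W$ and end the branch. Otherwise look for $v$ with
$$\rho(I+v)>\rho(I)\quad\text{and}\quad\rho(O+v)>\rho(O).$$
If there is none, the algorithm fails. If there is one, recurse on $(I+v,O)$ and $(I,O+v)$.

The sum $\rho(I)+\rho(O)$ strictly increases along each branch. So the depth is at most $2\ell$ and $|\mathcal W|\le4^\ell$.

Suppose the search does not fail. Every $X\subseteq V$ determines a branch on which $I\subseteq X$ and $O\subseteq\overline X$. Therefore
$$\text{every $X\subseteq V$ contains, or is disjoint from, a member of }\mathcal W. \tag{2}$$
Thus $\mathcal T_\ell(\mathcal W)$ satisfies (T1). Test (T2) by applying Lemma 2.1 to every triple $W_1,W_2,W_3\in\mathcal W$, with $R=V$, $U_j=\overline{W_j}$ and order bound $\ell-1$. Test (T3) directly. Return $\mathcal W$ if both axioms hold, and fail otherwise.

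Now let $\rho=r_{\mathcal T}$. If neither $I$ nor $O$ is spanning, their closures are small and do not cover $V$. So a suitable $v$ exists and the search does not fail.

All members of $\mathcal W$ are spanning. If $X\in\mathcal T$, then $X$ contains no member of $\mathcal W$, so $X\in\mathcal T_\ell(\mathcal W)$ by (2). Conversely, if $X\in\mathcal T_\ell(\mathcal W)$, then $\overline X$ is spanning, so $X\in\mathcal T$. Hence $\mathcal T_\ell(\mathcal W)=\mathcal T$ and the tests succeed. ∎

## 4. The exact algorithm

In Sections 4.1–4.3 we assume $n\ge3$. We are given a branch-decomposition of width $w$ and a certificate for a tangle $\mathcal T$ of order $\ell<w$. *Efficiently* means in time $2^{O(w)}n^{O(1)}$.

An *extension* is a tangle $\mathcal S\supseteq\mathcal T$ of order $\ell+1$. Its members of order less than $\ell$ are exactly the members of $\mathcal T$, so $r_{\mathcal T}=\min(r_{\mathcal S},\ell)$. We want to list all extensions.

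A *core* is a $\mathcal T$-spanning set of order at most $\ell$ that is not the union of two proper subsets of order at most $\ell$. We can test efficiently whether $B$ is a core. For the last condition, apply Lemma 2.1 with $R=B$, $U_1=B-a$ and $U_2=B-b$, for all $a,b\in B$.

**Lemma 4.1.** If $\mathcal S$ is an extension, every inclusion-minimal $\mathcal S$-big set $B$ is a core.

*Proof.* The set $B$ is $\mathcal S$-spanning, hence $\mathcal T$-spanning. By minimality, its proper subsets of order at most $\ell$ are $\mathcal S$-small. If two of them covered $B$, then together with $\overline B$ they would violate (T2). ∎

### 4.1 One family for all extensions

**Lemma 4.2.** We can efficiently construct a family $\mathcal F$ such that, for every extension $\mathcal S$, every $\mathcal S$-big set contains an $\mathcal S$-spanning member of $\mathcal F$.

*Proof.* **Construction.** Put all singletons in $\mathcal F$. Each internal node of the given decomposition partitions $V$ into three sides $Q_1,Q_2,Q_3$, each of order at most $w$. For each such node define
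$$\mu(O)=\sum_{i=1}^3 f[O\cap Q_i,\,Q_i]\in\{0,\dots,3w\}.$$
Run the following search on pairs $(Z,O)$, starting from $(\emptyset,\emptyset)$.

- If $Z$ is $\mathcal T$-spanning, add $Z+v$ to $\mathcal F$ for every $v\in V$, and end the branch.
- Otherwise look for $v$ with $r_{\mathcal T}(Z+v)>r_{\mathcal T}(Z)$ and $\mu(O+v)>\mu(O)$. If there is none, end the branch. If there is one, recurse on $(Z+v,O)$ and $(Z,O+v)$.

The sum $r_{\mathcal T}(Z)+\mu(O)$ strictly increases, so the depth is at most $\ell+3w$. The construction is therefore efficient.

**Choosing a node.** Fix an extension $\mathcal S$. It suffices to treat a minimal $\mathcal S$-big set $B$. Call $Q\subseteq V$ *absorbing* if there is a nonempty $D\subseteq Q\cap B$ with $f(B\setminus D)\le\ell$.

Two disjoint sets cannot both be absorbing. Their witnesses $D,D'$ would give $B=(B\setminus D)\cup(B\setminus D')$, contrary to Lemma 4.1.

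Suppose a singleton $\{v\}$ is absorbing. Then $v\in B$, and both $B-v$ and $\overline B$ are $\mathcal S$-small. By (T2), no $\mathcal S$-small set contains $v$. So $\{v\}$ is the required member of $\mathcal F$.

Assume now that no singleton is absorbing. Direct every edge of the decomposition away from a non-absorbing side, directing pendant edges away from their leaves. The tree has a sink, which must be an internal node. Its three sides $Q_1,Q_2,Q_3$ are non-absorbing. We claim that at this node
$$O\cap B=\emptyset\ \text{ and }\ v\in B\quad\Longrightarrow\quad\mu(O+v)>\mu(O). \tag{3}$$

To see this, let $v\in Q_i$, and let $C$ minimize $f$ on $[(O\cap Q_i)+v,\,Q_i]$. Since $C\cap B$ is nonempty and $Q_i$ is non-absorbing, $f(B\setminus C)>\ell\ge f(B)$. Posimodularity gives
$$f(C\setminus B)\le f(C)+f(B)-f(B\setminus C)<f(C).$$
Also $C\setminus B\in[O\cap Q_i,Q_i]$. So the $i$th term of $\mu(O)$ is strictly smaller than that of $\mu(O+v)$. The other terms agree, which proves (3).

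**Following a branch.** In the search at this node, follow the branch that maintains $Z\subseteq B$ and $O\cap B=\emptyset$. If $Z$ is not $\mathcal T$-spanning, the small set $\operatorname{cl}_{\mathcal T}(Z)$ does not contain $B$. By (3), any $v\in B\setminus\operatorname{cl}_{\mathcal T}(Z)$ satisfies both search conditions. So the branch continues until $Z$ is $\mathcal T$-spanning.

At that point $r_{\mathcal S}(Z)\ge\ell$. If $Z$ is $\mathcal S$-spanning, take any $v\in B$. Otherwise take $v\in B\setminus\operatorname{cl}_{\mathcal S}(Z)$, which exists by Lemma 2.2. In both cases $Z+v$ is an $\mathcal S$-spanning subset of $B$ that belongs to $\mathcal F$. ∎

Fix this family $\mathcal F$. It lets us turn a membership test into a certificate.

**Lemma 4.3.** There is an efficient deterministic algorithm that takes a membership oracle for an arbitrary family $\mathcal M$ of sets of order at most $\ell$. It either fails or returns a certificate for some tangle of order $\ell+1$. If $\mathcal M$ is an extension, it returns a certificate for $\mathcal M$. It queries membership only for sets of order at most $\ell$.

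*Proof.* Define $\rho(X)$ as follows. For each $W\in\mathcal F$ disjoint from $X$, compute the least minimizer $Y$ on $[X,\overline W]$. Record $f(Y)$ if $f(Y)\le\ell$ and $Y\in\mathcal M$. Let $\rho(X)$ be the smallest recorded value, or $\ell+1$ if nothing is recorded. Apply Lemma 3.1 to $\rho$, with order $\ell+1$.

It remains to show that $\rho=r_{\mathcal S}$ when $\mathcal M$ is an extension $\mathcal S$. Clearly $\rho\ge r_{\mathcal S}$. Suppose $X\subseteq Y^*\in\mathcal S$. By Lemma 4.2, the set $\overline{Y^*}$ contains an $\mathcal S$-spanning $W\in\mathcal F$. The corresponding minimizer $Y$ has $f(Y)\le f(Y^*)$. Its complement contains $W$ and so is not small. Thus $Y\in\mathcal S$ and $\rho(X)\le f(Y^*)$. ∎

### 4.2 Recovering an extension from a core

For a core $B$, define
$$\mathcal S_B=\{X: f(X)\le\ell,\ \ B\not\subseteq X,\ \ f(X\cap B)\le\ell\}.$$
Membership in $\mathcal S_B$ can be tested with two evaluations of $f$.

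**Lemma 4.4.** Let $\mathcal S$ be an extension and let $B$ be a minimal $\mathcal S$-big set. If some core $B'$ is disjoint from $B$, then $\mathcal S=\mathcal S_B$.

*Proof.* Since $B$ is a core, $\mathcal S_B$ cannot contain both a set and its complement. By (T1), it therefore suffices to prove $\mathcal S\subseteq\mathcal S_B$.

Let $X\in\mathcal S$. Certainly $B\not\subseteq X$. Suppose for a contradiction that $f(X\cap B)>\ell$. Submodularity gives $f(X\cup B)<\ell$, so $D_1=\overline X\setminus B$ has order less than $\ell$. As a subset of $\overline B$, it is $\mathcal S$-small.

The sets $X$, $D_1$ and $\overline X\cap B$ cover $V$, so $\overline X\cap B$ is not $\mathcal S$-small. It is a proper subset of $B$, because $X\cap B$ has positive order. Minimality of $B$ now gives $f(\overline X\cap B)>\ell$. By submodularity again, $D_2=X\setminus B$ has order less than $\ell$.

Both $B$ and $B'$ are $\mathcal T$-spanning. The sets $B'$ and $D_i\cup B'$ contain $B'$ and avoid $B$, so they have order at least $\ell$ by (1). Hence, for $i=1,2$,
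$$f(D_i\cap B')\le f(D_i)+f(B')-f(D_i\cup B')\le f(D_i)<\ell\le f(B').$$
So $D_1\cap B'$ and $D_2\cap B'$ are proper subsets of $B'$ of order less than $\ell$. They cover $B'$, because $D_1\cup D_2=\overline B$. This contradicts the assumption that $B'$ is a core. ∎

For $P\subseteq V$, compute the least minimizer on $[W,P]$ for every $W\in\mathcal F$ contained in $P$. Let $\mathcal C(P)$ consist of those minimizers that are cores. This list can be computed efficiently.

**Lemma 4.5.** Let $\mathcal S$ be an extension. If $P$ is $\mathcal S$-big and $\overline P$ is $\mathcal T$-spanning, then $\mathcal C(P)$ contains a minimal $\mathcal S$-big set.

*Proof.* Choose a minimal $\mathcal S$-big set $B\subseteq P$ and an $\mathcal S$-spanning $W\in\mathcal F$ contained in $B$. By (1), every set in $[W,P]$ has order at least $\ell$. So $B$ is a minimizer.

The least minimizer $C$ is contained in $B$ and has order $\ell$. It contains $W$, so it is $\mathcal S$-big. Thus $C=B$, which is a core by Lemma 4.1. ∎

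### 4.3 Listing the extensions

**Proposition 4.6.** We can efficiently compute a list of certificates for tangles of order $\ell+1$ that includes every extension of $\mathcal T$.

*Proof.* Given a set $X$ of order at most $\ell$, let the procedure Orient apply the first applicable rule below.

1. If $X$ is not $\mathcal T$-spanning, answer "small".
2. If $\overline X$ is not $\mathcal T$-spanning, answer "big".
3. If $\mathcal C(X)$ is empty, answer "small".
4. If $\mathcal C(\overline X)$ is empty, answer "big".
5. Declare $X$ *ambiguous*.

Every answer under rules 1–4 is correct for every extension. For rules 1 and 2, this holds because big sets of an extension are $\mathcal T$-spanning. For rules 3 and 4, it follows from Lemma 4.5.

Run the algorithm of Lemma 4.3, answering its membership queries with Orient.

Suppose no queried set is ambiguous. Output the resulting certificate, or the empty list if the run fails. For any extension $\mathcal S$, this run is identical to the run with a true membership oracle for $\mathcal S$. It therefore returns a certificate for $\mathcal S$.

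Suppose instead that some queried set $X$ is ambiguous. Stop the run. Apply Lemma 4.3 to $\mathcal S_B$ for each $B\in\mathcal C(X)\cup\mathcal C(\overline X)$, and output all certificates obtained.

To check this case, let $\mathcal S$ be an extension, and let $P\in\{X,\overline X\}$ be $\mathcal S$-big. By Lemma 4.5, $\mathcal C(P)$ contains a minimal $\mathcal S$-big set $B$. The nonempty list $\mathcal C(\overline P)$ contains a core disjoint from $B$. Lemma 4.4 gives $\mathcal S=\mathcal S_B$, so the output includes $\mathcal S$.

Efficient procedures are nested only to constant depth here, so the whole algorithm is efficient. ∎

### 4.4 Proof of Theorem 1

**Theorem 4.7.** Given a branch-decomposition of width $w$ on $n\ge3$ elements, we can compute $\operatorname{bw}(f)$ and certificates for all tangles of $f$ in time $2^{O(w)}n^{O(1)}$.

*Proof.* Start with the tangle of order $0$, which has certificate $\{\emptyset\}$. For $\ell=0,\dots,w-1$, apply Proposition 4.6 to every tangle of order $\ell$, and remove duplicates using the equality test.

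Every tangle of order $\ell+1$ extends a tangle of order $\ell$. So the new list consists exactly of the tangles of order $\ell+1$, and it has length $O(n)$. Each round uses only the explicit certificates from the previous round, so the costs of the rounds add. By duality, no tangle has order greater than $w$, and $\operatorname{bw}(f)$ is the largest order with a nonempty list. ∎

*Proof of Theorem 1.* We first decide whether $\operatorname{bw}(f)\le k$. Reject if some singleton has order greater than $k$. The cases $n=2$ and $k=0$ are then trivial. Otherwise, in time $2^{O(k)}n^{O(1)}$, either reject or find a decomposition of width $O(k)$. This can be done by [OS1], or by Proposition 5.1 below with $t=k$, whose proof is independent of this section. Then apply Theorem 4.7.

To construct a decomposition we use self-reduction, as in [OS2]. A partition $\mathcal P$ of $V$ defines a connectivity function $f_{\mathcal P}(\mathcal X)=f(\bigcup\mathcal X)$ on its parts. Start with the partition into singletons, and maintain $\operatorname{bw}(f_{\mathcal P})\le k$.

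While $|\mathcal P|\ge3$, some two parts can be merged while keeping this property: take two leaves with a common neighbor in an optimal decomposition of $f_{\mathcal P}$. Find such a pair by trying all pairs with the decision algorithm.

Every part that arises has order at most $k$, since it is a singleton of some $f_{\mathcal P}$ of branch-width at most $k$. When two parts remain, join the roots of their merge trees. This gives a decomposition of width at most $k$ after $O(n^3)$ decision calls. ∎

## 5. Approximation

We use the recursive splitting scheme of Oum and Seymour [OS1]. Cuts are found by minimizing $f$ minus a signed weight function. Svitkina and Fleischer [SF] used this idea, with random weights, for submodular sparsest cut. We construct the weights deterministically by the fourth moment method [Ber].

**Proposition 5.1.** Given integers $1\le t\le k$, in time $2^t(n+k)^{O(1)}$ we can find a branch-decomposition of width at most $110k^2/t$ or correctly report $\operatorname{bw}(f)>k$.

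We may assume that all singletons have order at most $k$. Put
$$b=\lfloor108k^2/t^2\rfloor+1,\qquad m=tb.$$
Then $108k^2/t<m\le108k^2/t+t$, and in particular $m\ge3k$. For a vector $\sigma$, write $\sigma(J)=\sum_{j\in J}\sigma_j$.

**Lemma 5.2.** In time $2^tm^{O(1)}$ we can construct a family $\Sigma$ of rational vectors in $[-1,1]^m$, each with coordinate sum zero, that has the following property. For every $J\subseteq\{1,\dots,m\}$ with $m/3\le|J|\le2m/3$, some $\sigma\in\Sigma$ satisfies $\sigma(J)>k$.

*Proof.* Take a field of size $q=2^d$ with $b\le q<2b$. Evaluate each polynomial of degree at most three at $b$ fixed distinct points, and apply a fixed balanced map from the field to $\{\pm1\}$. This gives a list $H$ of $q^4$ vectors in $\{\pm1\}^b$. A uniformly random member of $H$ has four-wise independent uniform coordinates.

For each $h\in H$ and $\varepsilon\in\{\pm1\}^t$, form the concatenation $s=(\varepsilon_1h,\dots,\varepsilon_th)$. Let $a$ be the mean of its coordinates, and add $\sigma=(s-a\mathbf1)/2$ to $\Sigma$.

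Given $J$, put $y=\mathbf1_J-(|J|/m)\mathbf1$. Then $\sigma(J)=\langle s,y\rangle/2$. Split $y$ into blocks $y_1,\dots,y_t$ of length $b$. All coordinates of $y$ have absolute value at least $1/3$, so $\|y_i\|_2\ge\sqrt b/3$.

For random $h\in H$, the variable $Z=\langle h,y_i\rangle$ satisfies $\mathbb EZ^2=\|y_i\|_2^2$ and $\mathbb EZ^4\le3\|y_i\|_2^4$. Hölder's inequality gives
$$\mathbb E|Z|\ge\frac{(\mathbb EZ^2)^{3/2}}{(\mathbb EZ^4)^{1/2}}\ge\sqrt{b/27}.$$
So some $h$ satisfies $\sum_i|\langle h,y_i\rangle|\ge t\sqrt{b/27}$. Choose each $\varepsilon_i$ to match the sign of $\langle h,y_i\rangle$. Then $\sigma(J)\ge\sqrt{mt/108}>k$. ∎

**Lemma 5.3.** Given $A$ with $f(A)\ge m$, in time $2^t(n+k)^{O(1)}$ we can partition $A$ into two sets of order less than $f(A)$, or correctly report $\operatorname{bw}(f)>k$.

*Proof.* The function $g(S)=f[S,\overline A]$ on subsets of $\overline A$ is monotone and submodular. It satisfies $g(\emptyset)=0$, $g(\overline A)=f(A)$ and $g\le f$. Enumerate $\overline A$ as $v_1,v_2,\dots$, and put
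$$x(v_i)=g(\{v_1,\dots,v_i\})-g(\{v_1,\dots,v_{i-1}\}).$$
These are nonnegative integers with sum $f(A)$. Submodularity gives $x(S)\le g(S)$ for all $S\subseteq\overline A$.

Place tokens $1,\dots,m$ on $\overline A$, with at most $x(v)$ tokens on each $v$. Let $J(X)$ be the set of tokens on $X$. Then
$$|J(X)|\le f(X\setminus A)\qquad\text{for all }X\subseteq V. \tag{4}$$

For each $\sigma\in\Sigma$, minimize the submodular function $f(X)-\sigma(J(X))$. Suppose some $X$ has a negative value. Since $\sigma\in[-1,1]^m$ has sum zero, (4) gives
$$f(X)<\sigma(J(X))\le\min\{|J(X)|,|J(\overline X)|\}\le\min\{f(X\setminus A),f(\overline X\setminus A)\}.$$
Apply posimodularity to $A,X$ and to $A,\overline X$. We obtain $f(A\setminus X)<f(A)$ and $f(A\cap X)<f(A)$, as required.

It remains to show that a negative value occurs when $\operatorname{bw}(f)\le k$. By (4), every element carries at most $k\le m/3$ tokens. So an optimal decomposition has an edge with at least $m/3$ tokens on each side. Otherwise we could direct every edge toward its side with more than $2m/3$ tokens, and neither a leaf nor an internal node could be a sink. For a side $X$ of this edge, Lemma 5.2 gives $\sigma$ with $\sigma(J(X))>k\ge f(X)$. ∎

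*Proof of Proposition 5.1.* Starting with $V$, recursively split each set $A$ with $|A|\ge2$ into two nonempty sets. If $f(A)<m$, split off an arbitrary element $v$. Then $f(A-v)\le f(A)+k<m+k$. If $f(A)\ge m$, use Lemma 5.3. Both parts are nonempty, since both have order less than $f(A)$.

Unless we reject, this takes $n-1$ splits, and every set produced has order less than $m+k\le110k^2/t$. Suppressing the root of the recursion tree gives the decomposition. ∎

*Proof of Theorem 2.* Reject if some singleton has order greater than $k$. Otherwise every decomposition has width at most $nk$, so we may assume $k\ge1$ and $\alpha<n$.

If $\alpha<110$, use Theorem 1. If $\alpha\ge110$, use Proposition 5.1 with $t=\lceil110k/\alpha\rceil\le k$. The width is at most $\alpha k$. Since $k\le\alpha t\le nt$, the running time is $2^{O(k/\alpha)}n^{O(1)}$.

For the polynomial-time statement, let $c$ be the largest order of a singleton, so that $c\le\operatorname{bw}(f)\le nc$. We may assume $c\ge1$. Try $k=c,2c,4c,\dots$ with $\alpha=\lceil k/\log n\rceil$. The first success comes within $O(\log n)$ trials and has $k\le2\operatorname{bw}(f)$. Its width is at most $k+k^2/\log n$. ∎

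## 6. The lower bound

The indistinguishability method is the one used in [SF]. Here it must hide an entire decomposition, and we use a lattice path matroid [BMN] to do so. For a matroid with rank function $r$, the connectivity function is $\lambda(X)=r(X)+r(\overline X)-r(V)$.

*Proof of Theorem 3.* Put $m=2\alpha k$, so $n=2m$.

**The matroid of large width.** The uniform matroid $U$ of rank $m$ has $\lambda(X)=\min(|X|,|\overline X|)$. Every decomposition has an edge with at least $n/3$ elements on each side. So $U$ has branch-width at least $n/3>\alpha k$.

**The matroids of small width.** For an ordering $\pi$ of $V$, let $P_i$ be its prefix of length $i$. Let the bases of $M_\pi$ be the $m$-element sets $B$ with
$$\bigl|\,2|B\cap P_i|-i\,\bigr|\le k\qquad\text{for all }i. \tag{5}$$
Taking every second element gives one such set.

To check the exchange axiom, let $B,B'$ be two such sets and let $e\in B\setminus B'$. The sequence $d_i=|B\cap P_i|-|B'\cap P_i|$ starts and ends at zero, and steps up at $e$. If it is positive just after $e$, let $e'$ be the first later element at which it returns to zero. Otherwise let $e'$ be the last earlier element at which it leaves zero. In both cases $e'\in B'\setminus B$. Every prefix count of $B-e+e'$ lies between those of $B$ and $B'$, so $B-e+e'$ satisfies (5).

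By (5), in $M_\pi$ we have $r(P_i)\le(i+k)/2$ and $r(\overline{P_i})\le m-(i-k)/2$. Hence $\lambda(P_i)\le k$. Singletons have order at most $1$, so the caterpillar tree following $\pi$ has width at most $k$.

**One query.** Fix $X\subseteq V$, and fix an $m$-element set $B$ with $X\subseteq B$ or $B\subseteq X$. If $B$ is a basis of $M_\pi$, then $X$ has rank $\min(|X|,m)$ in both $M_\pi$ and $U$.

For uniformly random $\pi$, the sequence $2|B\cap P_i|-i$ is a uniformly random walk with $2m$ steps $\pm1$ from zero to zero. Put $j=k+1\le m$. By the reflection principle, (5) fails with probability at most
$$2\,\frac{\binom{2m}{m+j}}{\binom{2m}{m}}
=2\prod_{i=1}^{j}\Bigl(1-\frac{j}{m+i}\Bigr)
\le2e^{-j^2/n}\le2e^{-k/(4\alpha)}.$$

**Many queries.** Consider an algorithm making at most $q$ queries, and fix its random choices. Its queries on $U$ do not depend on $\pi$. With probability at least $1-2qe^{-k/(4\alpha)}$ over $\pi$, they all have the same answers in $M_\pi$, and then the two runs coincide.

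Averaging over the algorithm's random choices, its acceptance probabilities on $U$ and on a random $M_\pi$ differ by at most $2qe^{-k/(4\alpha)}$. They must differ by at least $1/3$, which gives the bound. ∎

## 7. The dependence on the input size

The algorithm of [KO] calls the $n^{O(k)}$ algorithm of [OS2] only on instances with $2^{O(k)}$ elements. Substituting Theorem 1 for those calls makes the bound in Theorem 1 explicit as $2^{O(k)}n^6\log n$. For hypergraphs, their reduction can be implemented with flows.

A proper nonempty set $A\subset V$ is *titanic* if it has no partition into three possibly empty sets of order less than $f(A)$. Let $f\lhd A$ be obtained by merging $A$ into one element. We use the following consequence of [KO, Proposition 2.4]. If $A$ and $\overline A$ are both titanic, then $\operatorname{bw}(f)\le k$ if and only if both $f\lhd A$ and $f\lhd\overline A$ have branch-width at most $k$. Their decompositions can then be glued at the merged elements.

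*Proof of Corollary 4.* For a hypergraph, the ground set is the edge set, and $f(X)$ counts the vertices incident with both $X$ and $\overline X$. The carving-width of a graph is the branch-width of its dual hypergraph, so it suffices to treat hypergraphs. We may assume $k\ge1$.

Delete all vertices that lie in fewer than two edges. Reject if some edge still has more than $k$ vertices. With $n$ edges, the instance now has size $O(kn)$. Put $w=3k+2$. If $n\le2\cdot3^{w+1}$, apply Theorem 1, which takes time $2^{O(k)}$.

Otherwise consider the primal graph, in which two vertices are adjacent if they share an edge. If $\operatorname{bw}(f)\le k$, this graph has tree-width at most $3k/2$ [RS, (5.1)]. In time $2^{O(k)}n$, Korhonen's 2-approximation [Kor] lets us either reject or obtain a tree-decomposition with bags of size at most $w$. The standard conversion [RS] gives a branch-decomposition of width at most $w$. From it we obtain a set $A$ with $f(A)\le w$ and $|A|,|\overline A|\ge n/3$.

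We continue as in [KO, Proposition 4.1]. While one of $A,\overline A$ is the union of three subsets of smaller order, replace $A$ by the largest of these three subsets. There are at most $w$ rounds. At the end, both sides are titanic and have at least $n/3^{w+1}$ elements.

By the proof of Lemma 2.1, this takes $2^{O(k)}$ computations of greatest minimizers of order at most $w$. Each is a minimum cut computation in the incidence graph, with capacity one on the hypergraph's vertices. It takes $O(w)$ augmenting path searches, and hence time $k^{O(1)}n$.

Recurse on $f\lhd A$ and $f\lhd\overline A$. Both come from hypergraphs, obtained by replacing the edges of one side by their union. Their numbers of edges satisfy
$$(n_1-2)+(n_2-2)=n-2,\qquad 3\le n_i\le\bigl(1-\tfrac12\,3^{-w-1}\bigr)n.$$
So the recursion has depth $O(3^w\log n)$, and each level has at most $3n$ edges in total. The running time is $2^{O(k)}N\log N$. ∎
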